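\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Exp}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sD}{\mathsf D}
\newcommand{\bD}{\bar D}
\newcommand{\bG}{\bar G}
\newcommand{\fb}{\mathfrak b}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{O(\ell^{-\infty})}
\newcommand{\bad}{\mathrm{bad}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The stationary AKPZ equation]{The stationary AKPZ equation:\\
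two-loop diffusivity and Gaussian scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the stationary two-dimensional anisotropic KPZ equation
\[
\partial_tH=\tfrac12\Delta H+\lambda\big((\partial_1H)^2-(\partial_2H)^2\big)+\xi ,
\]
with a fixed ultraviolet cut-off and an arbitrary fixed $\lambda>0$. Cannizzaro, Erhard and
Toninelli showed that its bulk diffusivity $D(t)$ is of order $\sqrt{\log t}$, after Laplace
transform and up to powers of $\log\log t$. We prove that, as $t\to\infty$,
\[
D(t)^2=\frac{\lambda^2}{\pi}\log t
+\frac{\lambda^2}{2\pi}\Big(15\log\frac43-\frac{17}4\Big)\log\log t+C_\lambda+o(1).
\]
We also prove that, on the corresponding superdiffusive scale, the solution converges as a process
to the additive stochastic heat equation with diffusivity $\lambda\sqrt{2/\pi}$, and we find the
asymptotics of the variance of the height down to the constant order.
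\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The KPZ equation \cite{KPZ} for the height $H$ of a growing interface reads
\[
\partial_tH=\tfrac12\Delta H+\langle\nabla H,Q\nabla H\rangle+\xi ,
\]
with $Q$ a symmetric matrix and $\xi$ a space-time white noise. In two space dimensions it is
formally invariant under diffusive scaling, so power counting does not decide how it behaves at
large scales. Wolf's one-loop computation \cite{W} predicts that the effective coupling flows to
zero when $\det Q<0$. This paper is about the anisotropic KPZ (AKPZ) equation with
$Q=\lambda\,\mathrm{diag}(1,-1)$, which preserves the Gaussian free field (GFF) \cite{CES}.

To our knowledge, the best result for fixed $\lambda$ is that of Cannizzaro, Erhard and Toninelli
\cite{CET}. They proved that the bulk diffusivity grows like $\sqrt{\log t}$ in a Tauberian sense,
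up to a factor $(\log\log t)^{\pm(5+\delta)}$. A Gaussian scaling limit is expected (see the
introduction of \cite{CET}). It was established in \cite{CETweak} in the weak coupling regime,
where $\lambda$ tends to zero with the scale.

Sharper results are known for other critical models. For the two-dimensional stochastic Burgers
equation, Cannizzaro, Moulard and Toninelli \cite{CMT} found the constant in front of
$(\log t)^{2/3}$, with an error $(\log t)^{1/2+o(1)}$, and proved a superdiffusive central limit
theorem. This was extended to other nonlinearities in \cite{CKM}. Moulard \cite{M} obtained the
sharp constant and an invariance principle for the asymmetric exclusion process, improving on Yau's
$(\log t)^{2/3}$ law \cite{Yau}. Among models with $\sqrt{\log t}$ behaviour, the best understood
is the diffusion in the curl of the GFF. After \cite{CHT,CMOW}, Armstrong, Bou-Rabee and Kuusi
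\cite{ABK} found its constant, with an error $(\log t)^{1/4+\delta}$, and a quenched invariance
principle. Their proof homogenises a linear elliptic operator on $\R^d$.

\medskip
Here we obtain the sharp constant and the invariance principle for the AKPZ equation, for every
$\lambda>0$. We also expand $D(t)^2$ up to an error that tends to zero. The second term of the
expansion is a two-loop effect, and we know of no rigorous identification of such a term for any of
the models above.

Let us describe the difficulty informally. The resolvent method of \cite{LQSY,Yau,CET} attaches a
diffusivity $D_n(\ell)$ to the $n$-th Wiener chaos at logarithmic scale $\ell$, and relates them by
$D_n'\approx\beta/D_{n+1}$, with $\beta=\lambda^2/2\pi$. For any $c>0$ this is solved by
$c\sqrt{2\beta\ell}$ for even $n$ and $c^{-1}\sqrt{2\beta\ell}$ for odd $n$. An error made at the
cut-off scale, where there is no small parameter, is therefore never forgotten. To rule out
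$c\ne1$, one has to show that $n$ Fourier modes evolve nearly independently, each according to the
\emph{exact} two-point function. This is the mode-coupling approximation of \cite{BKS}, which is
used as a heuristic in \cite[Appendix B]{CET}.

We prove it, with error bounds, by means of an almost conserved quantity. Split the momenta of a
state in Fock space into $r$ clusters, so that the total momenta of the clusters are as small as
possible. The generator rarely changes this splitting, even though it acts non-perturbatively
inside each cluster. Two more ingredients are needed: a bound on the resolvent as an operator,
sharp up to powers of $\log\ell$, and the continuity of the diffusivity in the external momentum.

\subsection{The equation and the main results}

We use the regularisation of \cite{CET}. Let $\T_N^2$ be the torus of side $2\pi N$ and $\Pi$ the
projection on the Fourier modes $|k|\le1$. Let $H_N$ solve
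\begin{equation}\label{e:akpz}
\partial_tH_N=\tfrac12\Delta H_N+\lambda\mathfrak N[H_N]+\xi,\qquad
\mathfrak N[H]=\Pi\big((\Pi\partial_1H)^2-(\Pi\partial_2H)^2\big),
\end{equation}
started from an independent GFF with covariance $(-\Delta)^{-1}$. Modulo its spatial mean, $H_N$ is
a stationary Markov process \cite{CES}. The bulk diffusivity is given by the Green--Kubo formula
\[
D_N(t)=1+\frac{2\lambda^2}t\int_0^t\!\int_0^s\!\int_{\T_N^2}
\Exp\big[\mathfrak N[H_N](r,x)\,\mathfrak N[H_N](0,0)\big]\dd x\dd r\dd s .
\]
Throughout the paper,
\[
\beta=\frac{\lambda^2}{2\pi},\qquad \fb=15\log\frac43-\frac{17}4=0.0652\ldots
\]

\begin{theorem}\label{t:D}
Let $\lambda>0$. The limit $D(t)=\lim_{N\to\infty}D_N(t)$ exists for all $t>0$. There are
$C_\lambda\in\R$ and $C<\infty$ such that, as $t\to\infty$,
\begin{equation}\label{e:main}
D(t)^2=\frac{\lambda^2}\pi\log t+\frac{\lambda^2}{2\pi}\,\fb\,\log\log t+C_\lambda
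+O\Big(\frac{(\log\log t)^C}{\sqrt{\log t}}\Big).
\end{equation}
\end{theorem}

In particular, the \emph{difference} $D(t)-\lambda\sqrt{(\log t)/\pi}$ tends to zero, and its exact
order is $\log\log t/\sqrt{\log t}$. The quantity bounded in \cite[Theorem 1.1]{CET} is
$\mathcal D_N(\mu)=\mu\int_0^\infty e^{-\mu t}tD_N(t)\dd t$. The proof shows that
$\lim_N(\mu\mathcal D_N(\mu))^2$ also satisfies \eqref{e:main}, with $t=1/\mu$ and another constant
term.

Theorem \ref{t:D} tells us how to rescale. For $\eps\in(0,1)$ and a Schwartz function $\varphi$,
set
\[
\tau_\eps=\frac1{\eps^2\sqrt{|\log\eps|}},\qquad
H^\eps_N(t)[\varphi]=\int_{\R^2}H_N(\tau_\eps t,x/\eps)\,\varphi(x)\dd x .
\]
Let $h$ solve the stochastic heat equation on $\R^2$
\begin{equation}\label{e:she}
\partial_th=\frac{\nu}2\Delta h+\sqrt\nu\,\xi,\qquad \nu=\lambda\sqrt{2/\pi},
\end{equation}
started from an independent GFF. Although $h(0)$ is defined only modulo constants, the increments
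$h(t)-h(0)$ are well defined.

\begin{theorem}\label{t:clt}
Let $\lambda,T>0$. Let $\varphi_i,\psi_i$, $i\le n$, be real Schwartz functions with
$\int\psi_i=0$. As $N\to\infty$ and then $\eps\to0$,
\[
\mathbf X^{\eps}_N=\Big(H_N^\eps(0)[\psi_i],\
\big(H^\eps_N(t)[\varphi_i]-H^\eps_N(0)[\varphi_i]\big)_{t\le T}\Big)_{i\le n}
\]
converges in law in $\R^n\times C([0,T];\R^n)$ to the same functional $\mathbf X$ of $h$. That is,
for every bounded Lipschitz function $F$,
$\lim_{\eps\to0}\limsup_{N\to\infty}|\Exp F(\mathbf X_N^\eps)-\Exp F(\mathbf X)|=0$.
\end{theorem}

For a fixed test function, the variance of the height increment is shown in \cite{CET} to be
$O(\log t)$. Its leading term turns out to be that of the linear equation, and superdiffusivity
appears in the second term.

\begin{theorem}\label{t:var}
For $\lambda>0$ and a real Schwartz function $\varphi$ there is $C_{\lambda,\varphi}\in\R$ such
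that, as $t\to\infty$,
\[
\lim_{N\to\infty}\Exp\big(H_N(t)[\varphi]-H_N(0)[\varphi]\big)^2
=\frac{(\int\varphi)^2}{2\pi}\Big(\log t+\frac12\log\log t\Big)+C_{\lambda,\varphi}+o(1).
\]
\end{theorem}

\begin{remark}
We do not compute $C_\lambda$, which should depend on the cut-off. The proofs rely on the Gaussian
invariant measure, and say nothing about matrices $Q$ with $\det Q<0$ and non-zero trace.
\end{remark}

\subsection*{Organization of the article}
Section \ref{s:prelim} describes the generator in Fock space and takes the limit $N\to\infty$.
Section \ref{s:core} contains the resolvent estimates, which lead to a flow equation for the
diffusivity (Theorem \ref{t:flow}). The three theorems are deduced in Section \ref{s:proofs}. The
appendix evaluates some explicit integrals.

\subsection*{Notation}
We write $\hat\varphi(k)=\frac1{2\pi}\int\varphi(x)e^{-ik\cdot x}\dd x$, and $\theta_p$ for the
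polar angle of $p\in\R^2$. Scalar products are antilinear in the first argument. For a
multiplication operator $w\ge0$ we set $\|v\|_w^2=\langle v,wv\rangle$. The constants $c,C>0$ may
change from line to line, and may depend on $\lambda$ and on the test functions.

\section{Preliminaries}\label{s:prelim}

\subsection{The generator in Fock space}
Write $H_N=\frac1{2\pi N}\sum_{k\in\Z^2/N}h_ke^{ik\cdot x}$ and $u_k=|k|h_k$. At a fixed time the
$u_k$, $k\ne0$, are the Fourier coefficients of a white noise. Equation \eqref{e:akpz} becomes
\begin{equation}\label{e:sde}
\mathrm dh_k=\Big(-\frac12|k|u_k+\frac1N\sum_{p+q=k}K(p,q)u_pu_q\Big)\mathrm dt+\mathrm dB_k ,
\end{equation}
where the $B_k=\overline{B_{-k}}$ are the Fourier coefficients of a cylindrical Wiener process and
\[
K(p,q)=-\frac\lambda{2\pi}\cos(\theta_p+\theta_q)\,\one_{0<|p|,|q|\le1,\ |p+q|\le1}.
\]
We put $V(p,q)=|p+q|K(p,q)$.

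The following is the Fock space description of \cite{GP,CES,CET}, in infinite volume. A
\emph{configuration} of \emph{level} $n$ is an unordered $n$-tuple $\omega=\{k_1,\dots,k_n\}$ of
momenta in $\R^2$. Let $\cF_n$ be the $L^2$ space of the measure
$\mathrm d\omega=\mathrm dk_1\cdots\mathrm dk_n/n!$, and $\cF=\bigoplus_{n\ge0}\cF_n$. We write
$v_n$, $v_{>n}$, $v_{\le n}$ for the components of $v\in\cF$, and $\cN$ for multiplication by the
level. For $I\subset\omega$ let $k_I=\sum_{p\in I}p$, and let
$S(\omega)=\frac12\sum_{p\in\omega}|p|^2$.

An \emph{edge} is a triple $(\omega,p,q)$ with $p\in\omega$ and $q\in\R^2$. It leads from $\omega$
to the configuration $\omega'$ in which $p$ is replaced by the pair $e=\{q,p-q\}$. Equivalently, an
edge is a configuration $\omega'$ with a pair $e\subset\omega'$, and $\omega=\omega'_e$ is obtained
by merging $e$. The two descriptions are related by
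\begin{equation}\label{e:edge}
\int\mathrm d\omega\sum_{p\in\omega}\int\mathrm dq\ =\ 2\int\mathrm d\omega'\sum_{e\subset\omega'} .
\end{equation}
With $y=q-p/2$ we have
\begin{equation}\label{e:Sedge}
S(\omega')=S(\omega)-\tfrac14|p|^2+|y|^2\ge\tfrac12S(\omega)+|y|^2 .
\end{equation}
Writing $V_e=V(q,p-q)$, define $(A_+v)(\omega')=2\sum_eV_e\,v(\omega'_e)$, that is
\begin{equation}\label{e:A}
\langle v',A_+v\rangle=\int\mathrm d\omega\sum_{p\in\omega}\int\mathrm dq\,
V(q,p-q)\,\overline{v'(\omega')}\,v(\omega),
\end{equation}
and set
\[
A=A_+-A_+^*,\qquad L=-S+A .
\]
By Cauchy--Schwarz, $A_+:\cF_n\to\cF_{n+1}$ has norm at most $Cn^{3/2}$. The link with
\eqref{e:sde} is \cite[Lemmas 3.1 and 3.5]{CES}, recalled in \cite[Lemma 2.1]{CET}. On the Wiener
chaos expansion of a polynomial, the generator $L^N$ of $(u_k)$ acts by these same formulas, with
momenta in $(\Z^2/N)\setminus\{0\}$ and $\int\mathrm dk$ replaced by $N^{-2}\sum_k$.

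We need two variants of this setting.

\emph{Fibres.} All the operators preserve the total momentum. They therefore act on each
\emph{fibre} $\{k_1+\dots+k_n=k\}$, $n\ge1$, with the measure
$\mathrm dk_1\cdots\mathrm dk_{n-1}/n!$.

\emph{Colours.} Each momentum may carry a colour from a finite set. The momenta $q$ and $p-q$
inherit the colour of $p$, and sums over $e$ are restricted to monochromatic pairs. The resulting
space is a tensor power of $\cF$, and $L$ is the sum of the operators $L$ of the factors.

Identities \eqref{e:edge}--\eqref{e:A} hold in these variants. Statements about general vectors
$v,g$ below hold with or without colours, on $\cF$ and uniformly on all fibres, with the same
proof.

The next lemma uses the splitting into diagonal and off-diagonal terms of \cite{Yau} and
\cite[Section 3.1]{CET}. It is important for us that the power of $n$ is less than $2$.

\begin{lemma}\label{l:A}
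Let $w:(0,\infty)\to[0,\infty)$ be bounded and measurable, and let
$\bar w(x)=\int_{x\wedge1}^1w(y)\dd y/y$. There is $C_0$, depending only on $\lambda$, such that
for $v\in\cF_n$
\[
\Big|\,\|A_+v\|^2_{w(S)/S}-\beta\|v\|^2_{S\bar w(S)}\Big|\le C_0\,n^{3/2}\|w\|_\infty\|v\|_S^2 .
\]
\end{lemma}

\begin{proof}
Assume $\|w\|_\infty=1$ and expand $|A_+v|^2$ as a sum over pairs $e,e'$. By \eqref{e:edge}, the
terms $e=e'$ give $2\int\mathrm d\omega\,|v|^2\sum_p|p|^2I(\omega,p)$, where
\[
I(\omega,p)=\int K(p/2+y,p/2-y)^2\,\frac{w(S(\omega'))}{S(\omega')}\dd y .
\]
We claim that $I=\frac\beta4\bar w(S(\omega))+O(1)$, which gives the main term. The integrand
vanishes for $|y|>1$, so both sides are bounded if $S(\omega)\ge1/8$. Otherwise $|p|\le1/2$, and by
\eqref{e:Sedge} the regions $|y|\le|p|/2$ and $|y|\ge3/4$ contribute $O(1)$. In between, the
angular average of $K^2$ is $\beta/4\pi$ by Lemma \ref{l:angle}. The change of variable
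$x=S(\omega')$ proves the claim.

For $e\ne e'$, put $a_e=|V_ev(\omega_e')|$ and $\rho_{\{q,q'\}}=|q||q'|$, and use
$2a_ea_{e'}\le a_e^2\rho_{e'}/\rho_e+a_{e'}^2\rho_e/\rho_{e'}$. Let
$\Sigma=\sum_{k\in\omega}|k|\le\sqrt{2nS(\omega)}$. Since $|p|\le\Sigma$ and $|p|\le|q|+|p-q|$,
\[
|p|^2\sum_{e'\ne e}\frac{\rho_{e'}}{\rho_e}
\le|p|^2\Big(\frac\Sigma{|q|}+\frac\Sigma{|p-q|}+\frac{\Sigma^2}{|q||p-q|}\Big)
\le2|p|\Sigma^2\Big(\frac1{|q|}+\frac1{|p-q|}\Big).
\]
Also $2S(\omega')\ge\max(S(\omega),|q|^2)$, so that
$\int\mathrm dq/(|q|S(\omega'))\le CS(\omega)^{-1/2}$. The terms $e\ne e'$ are thus bounded by
$C\int\mathrm d\omega\,|v|^2\Sigma^3S^{-1/2}\le Cn^{3/2}\|v\|_S^2$.
\end{proof}

\subsection{The infinite volume limit}
Let $\cC$ be the set of vectors with finitely many non-zero components, each continuous with
compact support. Let $L_r$ be the compression of $L$ to the levels $n\ge r$.

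\begin{lemma}\label{l:gen}
The closure of $L_r$ on $\cC$, still denoted $L_r$, generates a contraction semigroup.
\end{lemma}

\begin{proof}
We have $\Re\langle v,L_rv\rangle=-\|v\|_S^2$. By the Lumer--Phillips theorem it suffices to show
that $1-L_r$ has dense range. The domain of the closure contains every $v$ with finitely many
components and $Sv\in\cF$. Let $g\in\cC$, let $L_{r,n}$ be the compression to the levels
$r,\dots,n$, and let $v=(1-L_{r,n})^{-1}g$. This inverse is a contraction from
$\|\cdot\|_{1/(1+S)}$ to $\|\cdot\|_{1+S}$. In the opposite direction, $A_+$ and $A_+^*$ have norm
at most $Cn^{3/4}$, by Lemma \ref{l:A} with $w(x)=x/(1+x)$.

We now argue as Combes and Thomas \cite{CT}. Conjugation by $e^{\vartheta\cN}$ multiplies $A_+$ by
$e^\vartheta$ and $A_+^*$ by $e^{-\vartheta}$. For $\vartheta=cn^{-3/4}$, a Neumann series shows
that the conjugated inverse has norm at most $2$. Hence $\|v_n\|\le C_ge^{-cn^{1/4}}$, and
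$(1-L_r)v=g-A_+v_n\to g$ as $n\to\infty$.
\end{proof}

For $\Re z>0$ let $R_r(z)=(z-L_r)^{-1}$, and let $\Theta=(-1)^{\cN}$. Then
\begin{equation}\label{e:bare}
\|R_r(z)g\|_{\Re z+S}\le\|g\|_{1/(\Re z+S)},\qquad R_r(z)^*=\Theta R_r(\bar z)\Theta .
\end{equation}
In the fibre $k$, level one consists of the multiples of a unit vector $1_k$, and
$A_+1_k=|k|f_k$, where $f_k(\{p,q\})=2K(p,q)$. We define the two-point function and the
diffusivity at frequency $z$ and momentum $k$ by
\[
s(t,k)=\langle1_k,e^{tL}1_k\rangle\in[-1,1],\qquad \sD(z,k)=1+2\langle f_k,R_2(z)f_k\rangle .
\]
The Schur complement formula gives
\begin{equation}\label{e:schur}
\hat s(z,k):=\int_0^\infty e^{-zt}s(t,k)\dd t=\frac1{z+\frac12|k|^2\sD(z,k)} .
\end{equation}

By the chaos decomposition, $\cF$ is the $L^2$ space of a white noise on $\R^2$. We realise $u_k$,
for $k\in(\Z^2/N)\setminus\{0\}$, as the element of $\cF_1$ equal to $N$ times the indicator of the
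square of side $1/N$ centred at $k$. The conditional expectation $E_N$ given these variables
averages kernels over these squares.

\begin{lemma}\label{l:vol}
As $N\to\infty$, $e^{tL^N}E_N\to e^{tL}$ strongly. Moreover $D_N(t)$ converges to a continuous
function $D(t)$, and for $\Re z>0$ and real Schwartz $\varphi$,
\begin{gather}
\int_0^\infty e^{-zt}\,tD(t)\dd t=z^{-2}\,\sD(z,0),\label{e:laplace}\\
\lim_{N\to\infty}\Exp\big(H_N(t)[\varphi]-H_N(0)[\varphi]\big)^2
=2\int|\hat\varphi(k)|^2\,\frac{1-s(t,k)}{|k|^2}\dd k .\label{e:var}
\end{gather}
\end{lemma}

\begin{proof}
As $V$ is bounded and Riemann integrable, $\|L^NE_Nv-E_NLv\|\to0$ for $v$ in the core $\cC$. By the
Trotter--Kurtz theorem \cite[Theorem 1.6.1]{EK}, this implies
$\|e^{tL^N}E_Nv-E_Ne^{tL}v\|\to0$ for every $v$, locally uniformly in $t$.

The same argument applies in the fibre $0$, where $E_N$ averages in $n-1$ of the variables and then
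symmetrises. Level one decouples there because $V(q,-q)=0$. The discrete fibre consists of the
centred translation invariant observables, and the discretisation $f^N$ of $f_0$ is
$\frac\lambda{2\pi N}\int\mathfrak N[H_N]\dd x$. Since
\[
tD_N(t)=t+2\int_0^t\!\int_0^{t'}\langle f^N,e^{rL^N}f^N\rangle\dd r\dd t',
\]
we get the convergence of $D_N$ and \eqref{e:laplace}.

The expectation in \eqref{e:var} equals
$N^{-2}\sum_k|\hat\varphi(k)|^2\Exp|h_k(t)-h_k(0)|^2$. By \eqref{e:sde}, the modes $|k|\le\delta$
contribute at most $C_t\delta^2$ in the limit. The first claim applies to the other modes, and we
let $\delta\to0$.
\end{proof}

\section{The flow of the diffusivity}\label{s:core}

In this section $\ell$ is a large parameter, and
\[
\mu=e^{-\ell},\quad \alpha=\ell^{-1/2},\quad n_*=\lceil(\log\ell)^{16}\rceil,\quad M=e^{n_*^2},\quad
\bD=\sD(\mu,0)\ge1,\quad \gamma_k=\tfrac12\bD|k|^2 .
\]
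We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le(\log\ell)^Cb$ for some $C$ and all large $\ell$.
A quantity is \emph{negligible}, or $\negl$, if it is $O(\ell^{-p})$ for every $p$. For instance
$\log M\prec1$, while $(2/e)^{n_*}$ and $e^{Cn_*}M^{-c}$ are negligible.

A number $x>0$ is \emph{moderate} if $M^{-j}\mu\le x\le M^j\mu$. A complex $z$ is moderate if
$\Re z$ and $|z|$ are. A momentum $k$ is \emph{small} if $|k|^2\le M^j\mu$. Here $j$ does not depend
on $\ell$. Each statement holds for every $j$, with constants depending on $j$, so we may multiply
moderate numbers by fixed powers of $M$. The levels $r,r'$ below are also fixed as $\ell\to\infty$.

The aim of the section is the following theorem, in which
\[
\Psi(\zeta)=\int_0^1\frac{1-x^2}{1+x+\zeta}\dd x,\qquad\Psi(\infty)=0 .
\]

\begin{theorem}\label{t:flow}
For moderate $z$ and small $k$,
\begin{equation}\label{e:oneloop}
\sD(z,k)=\bD+\frac\beta{\bD}\Big[\log\frac\mu{z+\gamma_k/2}
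+\cos(4\theta_k)\,\Psi\Big(\frac{2z}{\gamma_k}\Big)\Big]+O_\prec(\alpha^2).
\end{equation}
Uniformly in $h\in[0,1]$,
\begin{equation}\label{e:twoloop}
\sD(\mu e^{-h},0)=\bD+\frac{\beta h}{\bD}+\frac{\beta^2}{\bD^3}\Big(\fb h-\frac{h^2}2\Big)
+O_\prec(\alpha^4).
\end{equation}
\end{theorem}

\subsection{An a priori bound on the resolvent}
For moderate $z$, set
\[
Z=(1+C_0/\beta)\,n_*^{3/2},\qquad \Lambda(x)=Z+\min\big(\tfrac\ell2,\log^+\tfrac1x\big),\qquad
W=|z|+S\Lambda^{1/2},
\]
where $\Lambda$ stands for $\Lambda(S)$. Let $\|v\|_\pm=\|v\|_{W^{\pm1}}$. Unless we say otherwise,
$\|B\|$ denotes the norm of an operator $B$ from $\|\cdot\|_+$ to $\|\cdot\|_-$, so that
$\|B^*\|=\|B\|$. We cut the hierarchy at level $n_*$, with an absorbing boundary term. On the levels
$r,\dots,n_*$, let
\[
G_r=G_r(z)=\big(z-L_{r,n_*}+S\Lambda^{1/2}\one_{\cN=n_*}\big)^{-1}.
\]
As in \eqref{e:bare}, $G_r(z)^*=\Theta G_r(\bar z)\Theta$.

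\begin{proposition}\label{p:apriori}
On the levels $n\le n_*$ we have $\|A_+\|\le C$. If $v=G_rg$, then
\begin{equation}\label{e:poincare}
\|v\|_+\le C\log\ell\,\big(Z^{1/4}|\langle v,g\rangle|^{1/2}+\|g_{>r}\|_-\big).
\end{equation}
In particular $\|G_rg\|_+\le CZ^{1/2}(\log\ell)^2\|g\|_-\prec\|g\|_-$.
\end{proposition}

\begin{proof}
The function $w(x)=x/(|z|+x\Lambda(x)^{1/2})$ satisfies $w\le Z^{-1/2}$ and
$\bar w\le C\Lambda^{1/2}$. Lemma \ref{l:A} gives $\|A_+v\|_-\le C\|v\|_{S\Lambda^{1/2}}$, and the
first claim follows.

Let $E=|\langle v,g\rangle|$. Pair the equation for $v$ with $v$. The real part gives
\begin{equation}\label{e:energy}
\|v\|_S^2+\|v_{n_*}\|_{S\Lambda^{1/2}}^2\le E .
\end{equation}
The modulus then gives $|z|\|v\|^2\le2E+C\|v\|_+\|v\|_{S\Lambda^{1/2}}$, and hence
\begin{equation}\label{e:mass}
\|v\|_+\le C\big(\sqrt E+\|v\|_{S\Lambda^{1/2}}\big).
\end{equation}

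To bound the last norm, we lower the exponent of $\Lambda$ slightly, which makes $A_+$ dominate
$A_+^*$. Let $a=\frac12-\frac1{\log\ell}$, so that $\Lambda^a\le\Lambda^{1/2}\le e\Lambda^a$. Put
\[
|v|_1=\|v\|_{S\Lambda^a},\qquad |g|_{-1}=\|\one_{S\ge\sqrt\mu}\;g\|_{\Lambda^{a-1}/S}\le C\|g\|_- .
\]
For $w=\Lambda^{a-1}\one_{[\sqrt\mu,\infty)}$ we have $\bar w=(\Lambda^a-Z^a)/a$. By Lemma
\ref{l:A} and \eqref{e:energy},
\begin{equation}\label{e:lower}
|A_+v_{<n_*}|_{-1}^2\ge\frac\beta a|v|_1^2-CZ^{1/2}E .
\end{equation}
For $w=\Lambda^{-a}$ we have $\bar w=(\Lambda^{1-a}-Z^{1-a})/(1-a)$ on $[\sqrt\mu,\infty)$. By the
choice of $Z$, the negative term absorbs the error in Lemma \ref{l:A}. So if $\phi$ is supported on
$\{S\ge\sqrt\mu\}$ and on levels at most $n_*$, then
$\|A_+\phi\|^2_{\Lambda^{-a}/S}\le\frac\beta{1-a}\|\phi\|^2_{S\Lambda^{1-a}}$. By duality,
\begin{equation}\label{e:upper}
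|A_+^*v|_{-1}^2\le\frac\beta{1-a}|v|_1^2 .
\end{equation}
On the levels $r+1,\dots,n_*$ the equation for $v$ reads
\[
A_+v_{<n_*}=A_+^*v+zv+Sv+S\Lambda^{1/2}v_{n_*}-g .
\]
Here $|zv|_{-1}\le\mu^{1/8}\|v\|_+$, because $|z|\le\mu^{3/4}$. The next two terms are at most
$\sqrt E$ each, by \eqref{e:energy}. With \eqref{e:lower} and \eqref{e:upper}, we obtain
\[
\Big(\sqrt{\frac\beta a}-\sqrt{\frac\beta{1-a}}\Big)|v|_1
\le CZ^{1/4}\sqrt E+\mu^{1/8}\|v\|_++C\|g_{>r}\|_- .
\]
The bracket is at least $c/\log\ell$. Inserting this in \eqref{e:mass} proves \eqref{e:poincare}.
The last claim follows from $E\le\|v\|_+\|g\|_-$.
\end{proof}

\begin{lemma}\label{l:trunc}
Let $g\in\cF_{r'}$ with $r'\ge r$ and $\|g\|_-\le1$. Then $\|(G_rg)_{n_*}\|_+$ and
$\|(R_rg-G_rg)_{\le n_*}\|_+$ are negligible. If $z$ is real, so is $\sqrt z\,\|R_rg-G_rg\|$.
\end{lemma}

\begin{proof}
Conjugation by $e^{\vartheta\cN}$ changes $G_r^{-1}$ by an operator of norm at most $C\vartheta$.
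The last bound of Proposition \ref{p:apriori} thus survives, up to a factor $2$, for
$\vartheta=cZ^{-1/2}(\log\ell)^{-2}$. Since $\vartheta n_*\ge c(\log\ell)^2$, the first claim
follows.

Consequently $\varrho=(S\Lambda^{1/2}+A_+)(G_rg)_{n_*}$ is negligible in $\|\cdot\|_-$, and
$v:=R_rg-G_rg=R_r\varrho$. Let $T=|z|+S$, so that $T\le W\le\ell T$. For real $z$ we conclude by
\eqref{e:bare}.

For complex $z$, let $v'=v_{\le n_*+1}$ and $E=|\langle v',\varrho\rangle|$, so that
$\|v\|_S^2\le E$. Lemma \ref{l:A} with $w=1$ and the bound $S\log^+(1/S)\le C\ell T$ give
$\|A_+v'\|_{1/S}\le C\sqrt\ell\,\|v'\|_T$. Pairing $(z-L_r)v=\varrho$ with $v'$, we find
\[
|z|\|v'\|^2\le2E+C\sqrt\ell\,\|v'\|_T\|v\|_S .
\]
Hence $\|v'\|_T^2\le C\ell E$, and $\|v'\|_T\le C\ell\|\varrho\|_{1/T}$ is negligible.
\end{proof}

Direct integration gives $\|f_k\|_-^2\le C\sqrt\ell$ and $\|f_0\|_-^2\ge c\sqrt\ell$. Therefore
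\begin{equation}\label{e:DG}
\sD(z,k)=1+2\langle f_k,G_2(z)f_k\rangle+\negl,\qquad \sqrt\ell\prec\bD\prec\sqrt\ell .
\end{equation}
For the lower bound on $\bD$, let $v=G_2(\mu)f_0$. Then
$\|f_0\|_-^2\le C\|v\|_+^2\prec\langle v,f_0\rangle$ by \eqref{e:poincare}.

\subsection{Clusters}\label{s:clusters}
In this subsection all operators are compressed to the levels $r,\dots,n_*$, and there are at most
$r$ colours. The number $\kappa$ is always moderate, and $Q_\kappa=\one_{S\le\kappa}$.

We say that $B$ \emph{lives on} a set $\cE$ of edges if it is given by \eqref{e:A} with $V$ replaced
by a function of the edge that is bounded in modulus by $|V|\one_\cE$. We denote by $|\cE|$ the
supremum over $(\omega,p)$ of the area of $\{q:(\omega,p,q)\in\cE\}$.

\begin{lemma}\label{l:edges}
If $B$ lives on $\cE$, then $\|B\|\le\ell$. Moreover:
\begin{enumerate}
\item[(i)] if $|z|+S(\omega')\ge b$ on $\cE$, then $\|B\|^2\le Cn_*^2|\cE|/b$;
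\item[(ii)] if $|\cE|\le\kappa$, then $\|B\|\prec\alpha$. In particular
$\|Q_\kappa A_+\|\prec\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz in \eqref{e:A} with the weight $W(\omega')$, and use $|V|\le C|p|$ and
\eqref{e:edge}. This gives
\[
\|B\|^2\le Cn_*^2\sup_{\omega,p}\frac{S(\omega)}{W(\omega)}
\int_{|y|\le1}\frac{\one_\cE(\omega,p,q)}{W(\omega')}\dd q .
\]
The first claim and (i) follow. In (ii), the edges with $S(\omega')\ge\ell^2\kappa$ are covered by
(i). On the other edges $\Lambda\ge\ell/2$ at both ends, by \eqref{e:Sedge}. The supremum is then at
most $C\alpha\int_{|y|^2\le\ell^2\kappa}(|z|+\sqrt\ell\,|y|^2)^{-1}\dd y\prec\alpha^2$.
\end{proof}

A \emph{clustering} of $\omega$ is a partition $\pi$ of $\omega$ into $r$ non-empty monochromatic
blocks. Its energy is $\frac12\sum_{I\in\pi}|k_I|^2$, and $\sigma(\omega)$ denotes the least energy
of a clustering. Note that
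\begin{equation}\label{e:sigma}
\sigma\le n_*S,\qquad \sigma=S\ \text{ on level }r .
\end{equation}
Distinct clusterings have energies that are distinct polynomials on each fibre. Indeed, the energy
is invariant under transfers of momentum between two particles exactly when they lie in the same
block. So the optimal clustering $\pi^*(\omega)$ is almost everywhere unique.

Along an edge, a clustering of $\omega$ induces one of $\omega'$ with the same energy. Hence
$\sigma(\omega')\le\sigma(\omega)$, and we call the edge \emph{bad} if the inequality is strict. An
edge is bad exactly when $\pi^*(\omega')$ separates $q$ from $p-q$. Let $\cE_\kappa$ be the set of
bad edges with $\sigma(\omega')\le\kappa$. On such an edge $|q+k_I|^2\le2\kappa$ for some
$I\subset\omega\setminus\{p\}$, so
\begin{equation}\label{e:area}
|\cE_\kappa|\le2\pi\,2^{n_*}\kappa .
\end{equation}
The right-hand side is still moderate. This is why the factor $2^{n_*}$ is harmless.

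Our first application is that a source at high momenta has almost no effect at low momenta.

\begin{proposition}\label{p:local}
Let $g\in\cF_r$ with $\|g\|_-\le1$, and $v=G_rg$. If $Q_{M\kappa}g=0$, then $\|Q_\kappa v\|_+$ is
negligible. For any such $g$, whether or not $Q_{M\kappa}g=0$,
\begin{equation}\label{e:higher}
\|Q_\kappa v_{>r}-Q_\kappa G_{r+1}Q_{M\kappa}A_+v_r\|_+=\negl,\qquad
\|Q_\kappa v_{>r}\|_+\prec\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Let $\kappa_i=n_*e^{in_*}\kappa$ and $P_i=\one_{\sigma\le\kappa_i}$. Suppose $Q_{M\kappa}g=0$. For
fixed $i$ and large $\ell$ we have $P_ig=0$ by \eqref{e:sigma}, and so $P_iv=G_r[P_i,A]v$. The
commutator $[P_i,A_+]$ lives on the edges with $\sigma(\omega')\le\kappa_i<\sigma(\omega)$, which
belong to $\cE_{\kappa_i}$. Those with $\sigma(\omega)>\kappa_{i+1}$ have
$S(\omega')\ge\kappa_{i+1}/(2n_*)$, and their contribution is negligible by \eqref{e:area} and Lemma
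\ref{l:edges}(i). The others have both ends in the support of $P_{i+1}$. Lemma \ref{l:edges}(ii) and
Proposition \ref{p:apriori} give
\[
\|P_iv\|_+\prec\alpha\|P_{i+1}v\|_++\negl .
\]
Thus $\|P_0v\|_+\prec\alpha^i$ for every $i$. Since $Q_\kappa\le P_0$, the first claim follows.

For \eqref{e:higher}, note that $v_{>r}=G_{r+1}A_+v_r$. Apply the first claim at level $r+1$ to
$(1-Q_{M\kappa})A_+v_r$, and use $\|Q_{M\kappa}A_+\|\prec\alpha$.
\end{proof}

We now compare $G_r$ with a model of independent clusters. Its states are the pairs $(\omega,\pi)$,
with $\pi$ any clustering of $\omega$, and its measure is $\mathrm d\omega$ times the counting
measure. Momenta split and merge only within a block. We mark its operators with a tilde. Numbering
the blocks, and recording the number as an extra colour, identifies this model with a reducing
subspace of a coloured model. All our estimates therefore apply to it.

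Level $r$ of the cluster model is $\cF_r$. The semigroup of a coloured model is a tensor product, so
the compression of $\tilde R_r(z)$ to level $r$ is the multiplication by
\[
m(z,\omega)=\int_0^\infty e^{-zt}\prod_{p\in\omega}s(t,p)\dd t .
\]
The energy of $\pi$ is conserved, and we let $\tilde P_\kappa$ be the indicator that it is at most
$\kappa$. Finally, set
\[
(J\tilde v)(\omega)=\tilde v(\omega,\pi^*(\omega)),\qquad \Delta=J\tilde A-AJ .
\]
The map $J$ is a contraction, commutes with $S$ and $\cN$, and is the identity on level $r$.

\begin{proposition}\label{p:factor}
We have
\begin{equation}\label{e:Delta}
\|\Delta\tilde P_\kappa\|\prec\alpha,\qquad
\|\Delta\tilde P_\kappa-Q_{M\kappa}\Delta\tilde P_\kappa Q_{M\kappa}\|=\negl .
\end{equation}
If $g=Q_\kappa g\in\cF_r$ and $\tilde v=\tilde G_rg$, then $\tilde v=\tilde P_\kappa\tilde v$ and
\begin{equation}\label{e:factor}
G_rg=J\tilde v-G_r\Delta\tilde v,\qquad \|(G_rg)_r-mg\|_+\prec\alpha\|g\|_- .
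\end{equation}
\end{proposition}

\begin{proof}
Let $A_+^\bad$ be the part of $A_+$ on bad edges, and $\tilde A_+^\bad$ the part of $\tilde A_+$ on
edges that become bad edges when the clustering is forgotten. A pair $e\subset\omega'$ lies in a
block of $\pi^*(\omega')$ exactly when the edge is not bad. In that case $\pi^*(\omega')$ is induced
by $\pi^*(\omega)$. Therefore
\[
J\tilde A_+=(A_+-A_+^\bad)J,\qquad \tilde A_+J^*=J^*(A_+-A_+^\bad)+\tilde A_+^\bad J^*,
\]
and so
\[
\Delta=-A_+^\bad J+(A_+^\bad)^*J-J(\tilde A_+^\bad)^* .
\]
On the support of $\tilde P_\kappa$ we have $\sigma\le\kappa$, so only edges of $\cE_\kappa$ appear
in $\Delta\tilde P_\kappa$. Now \eqref{e:area} and Lemma \ref{l:edges}(ii) give the first bound in
\eqref{e:Delta}. Edges with $S(\omega')\ge M\kappa/2$ are negligible by Lemma \ref{l:edges}(i), and
the others have $S\le M\kappa$ at both ends. This gives the second bound.

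The identity in \eqref{e:factor} follows from $G_r^{-1}J=J\tilde G_r^{-1}+\Delta$. The estimate then
follows from Proposition \ref{p:apriori} and Lemma \ref{l:trunc}, applied to both models.
\end{proof}

\subsection{Dependence on the total momentum}
Momenta of order one make a contribution to $\sD(z,k)$ that we cannot compute. We have to know that
it does not depend on $k$.

\begin{proposition}\label{p:cont}
If $z$ is real and moderate and $|k|^2\le z/M$, then $\sD(z,k)-\sD(z,0)$ is negligible.
\end{proposition}

\begin{proof}
\textbf{Step 1: smoothing the vertex.} Let $\delta=e^{-n_*}$ and
\[
\Xi=\{|p|\le2\delta\sqrt z\}\cup\{1-2\delta\le|p|\le1\}.
\]
Choose a smooth radial $\chi$, with values in $[0,1]$, supported in $\{\delta\sqrt z\le|p|\le1\}$,
equal to $1$ on $\{|p|\le1\}\setminus\Xi$, and with $|\nabla^i\chi(p)|\le C_i(\delta|p|)^{-i}$. Fix
also a smooth $\chi_0$, supported in the unit disc and equal to $1$ for $|p|\le1/2$. Define $A'$ and
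$f'$ by the smooth kernels
\[
V'(p,q)=V(p,q)\chi(p)\chi(q)\chi(p+q),\qquad f'(p,q)=2K(p,q)\chi(p)\chi(q)\chi_0(p+q).
\]
Let $L'$ be the compression of $-S+A'$ to the levels $2,\dots,n_*$, and $R'=(z-L')^{-1}$. With
$T=z+S$, the operator $R'$ is a contraction from $\|\cdot\|_{1/T}$ to $\|\cdot\|_T$. Put
$d(p)=\langle f'_p,R'f'_p\rangle$, computed in the fibre $p$. We claim that
\begin{equation}\label{e:smooth}
\sD(z,p)=1+2d(p)+\negl,\qquad|p|\le1/2 .
\end{equation}

Let $P(\omega)$ be the indicator that $k_I\in\Xi$ for some non-empty $I\subsetneq\omega$. It cannot
decrease along an edge. If it increases, the new set $I$ contains exactly one of the two new
momenta. When $k_I$ is in the small disc, such edges form a set with
$|\cE|\le C2^{n_*}\delta^2z$. When $k_I$ is in the annulus, they form a set with
$|\cE|\le C2^{n_*}\delta$ on which $S(\omega')\ge1/(8n_*)$. By Lemma \ref{l:edges}(i), every
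operator that lives on the edges where $P$ increases is negligible.

This applies to $[P,A_+]$. Since $\|Pf_p\|_-$ is negligible too, $v=G_2f_p$ satisfies
$\|Pv\|_+=\negl$. On an edge with $V\ne V'$ we have $P(\omega')=1$, because $\omega$ has level at
least two. So either $P$ increases along this edge, or $P=1$ at both ends. It follows that
$\|(A-A')v\|_-$ is negligible. The boundary term is negligible by Lemma \ref{l:trunc}. Hence
$\|(z-L')v-f'_p\|_-$ is negligible, and \eqref{e:smooth} follows from \eqref{e:DG}.

The function $d$ is continuous. Indeed, $L'$ is bounded on configurations in the unit disc,
each $\langle f_p',(L')^if_p'\rangle$ is continuous in $p$, and
$R'=\int_0^\infty e^{-zt}e^{tL'}\dd t$.

\smallskip
\textbf{Step 2: shifting the total momentum.} We work on the whole of $\cF$, in the position
variables $x_1,\dots,x_n\in\R^2$. Let $x^{\max}\in\R^2$ be their coordinatewise maximum, and let $U$
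be the multiplication by $e^{ik\cdot x^{\max}}$. It is unitary, and
$\|\nabla Uv-U\nabla v\|\le|k|\|v\|\le M^{-1/2}\|v\|_T$. So $U$ and $U^*$ are bounded for
$\|\cdot\|_T$, and $U^*SU-S$ is negligible as an operator from $\|\cdot\|_T$ to $\|\cdot\|_{1/T}$.

We show the same for $U^*A'_+U-A'_+$. By a dyadic decomposition, $V'$ is a sum of $O(\ell^3)$ terms
\[
p^{(i)}\,(p+q)^{(i')}\,\rho_1^{-1}a_0(p+q)\,a_1(p)\,a_2(q),
\]
where superscripts denote coordinates. Each $a_l$ is supported in a dyadic annulus of radius
$\rho_l\ge c\delta\sqrt z$, and its derivatives of order $i$ are at most $C_i(\delta\rho_l)^{-i}$.
Its inverse Fourier transform thus obeys
$|\check a_l(x)|\le C\delta^{-5}\rho_l^2(1+\rho_l|x|)^{-5}$. Up to a normalisation which costs a
factor $Cn_*^{3/2}$, such a term contributes
$\langle\partial_{x_1}^{(i)}v',\mathcal T\partial_{x_0}^{(i')}v\rangle$ to
$\langle v',A_+'v\rangle$, where
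\[
(\mathcal T\phi)(x_1,x_2,x')=\rho_1^{-1}\iint\check a_1(x_1-y)\,\check a_2(x_2-y)\,
\check a_0(y-x_0)\,\phi(x_0,x')\dd y\dd x_0
\]
and $x'$ denotes the other variables. Any operator of this form has $L^2$ norm at most
$\rho_1^{-1}\|\check a_1\|_{L^2}\|\check a_2\|_{L^1}\|\check a_0\|_{L^1}$, as one sees by expanding
the square. Here this is at most $C\delta^{-15}$. In $[U,\mathcal T]$ the integrand acquires a
factor bounded by $C|k|(|x_1-y|+|x_2-y|+|y-x_0|)$. The same estimate, applied to the absolute
values, bounds the $L^2$ norm of $[U,\mathcal T]$ by $C\delta^{-16}|k|/\sqrt z$. As
$\delta^{-16}M^{-1/2}$ is negligible, so is $U^*A_+'U-A'_+$. By the resolvent identity,
$U^*R'U-R'$ is negligible from $\|\cdot\|_{1/T}$ to $\|\cdot\|_T$.

Define $F:\cF_1\to\cF_2$ by $(F\phi)(p,q)=f'(p,q)\phi(p+q)$. From $\|\cdot\|$ to $\|\cdot\|_{1/T}$
it has norm at most $C\sqrt\ell$. The argument above, without the derivative on $v$, shows that
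$U^*FU-F$ is negligible in this norm. Therefore $U^*(F^*R'F)U-F^*R'F$ is negligible on $\cF_1$. But
$F^*R'F$ is the Fourier multiplier $d$, and $U=e^{ik\cdot x}$ on $\cF_1$. So the essential supremum
of $|d(\cdot+k)-d|$ is negligible. By continuity so is $d(k)-d(0)$, and \eqref{e:smooth} concludes
the proof.
\end{proof}

\subsection{One loop}
Increments of $\sD$ in $z$ involve only low momenta.

\begin{lemma}\label{l:incr}
Let $z,z',\kappa$ be moderate, with $\kappa\ge M^2\max(|z|,|z'|)$. Let $k\in\R^2$ and
$g=Q_\kappa f_k$. Then $\|g\|_-^2\prec\alpha$, $|z|\,\|G_2(z)f_k\|^2\prec\alpha$, and
\begin{equation}\label{e:incr}
\sD(z,k)-\sD(z',k)=2\langle g,G_2(z)g\rangle-2\langle g,G_2(z')g\rangle+\negl .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is a direct integration. For $v=G_2(z)(f_k-g)$,
\[
|z|\|v\|^2\le\|Q_{M|z|}v\|_+^2+M^{-1}\|v\|_+^2=\negl
\]
by Proposition \ref{p:local}. Since $|z|\|G_2g\|^2\prec\|g\|_-^2$, the second bound follows. For
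real $\phi\in\cF_2$ we have
$\partial_z\langle\phi,G_2\phi\rangle=-\langle\Theta\overline{G_2\phi},G_2\phi\rangle$. Hence
$z\partial_z(\langle f_k,G_2f_k\rangle-\langle g,G_2g\rangle)$ is negligible. Integrate from $z'$ to
$z$ along two circular arcs and a real segment. This path is moderate and has
$\int|\mathrm dz|/|z|\prec1$, so \eqref{e:incr} follows from \eqref{e:DG}.
\end{proof}

Let $z$ be moderate, $k$ small and $z'=M(|z|+|k|^2+\mu)$. By Proposition \ref{p:cont},
\begin{equation}\label{e:chain}
\sD(z,k)-\bD=\big[\sD(z,k)-\sD(z',k)\big]+\big[\sD(z',0)-\sD(\mu,0)\big]+\negl .
\end{equation}
With Lemma \ref{l:incr} and Proposition \ref{p:apriori}, this gives
\begin{equation}\label{e:zero}
\sD(z,k)=\bD+O_\prec(\alpha).
\end{equation}

\begin{lemma}\label{l:s}
Let $b>0$ be moderate, $k$ small, and $\delta(t,k)=s(t,k)-e^{-\gamma_kt}$. Then
\[
\sup_{t\ge0}e^{-bt}|\delta(t,k)|\prec\frac{\alpha^2\gamma_k}{b+\gamma_k},\qquad
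\int_0^\infty e^{-2bt}\delta(t,k)^2\dd t\prec\frac{\alpha^4}{b+\gamma_k}.
\]
\end{lemma}

\begin{proof}
Let $\Re z=b$. If $|z|\le M(b+\gamma_k)$, then \eqref{e:schur}, \eqref{e:DG} and \eqref{e:zero} give
\[
|\hat s(z,k)-(z+\gamma_k)^{-1}|\prec\alpha^2\gamma_k|z+\gamma_k|^{-2}.
\]
For larger $|z|$ we use the bound $|\sD(z,k)|\le C\ell$, which follows from \eqref{e:bare}. The
difference is then at most $C\ell\gamma_k|z|^{-2}$. Laplace inversion and Plancherel's identity give
the two claims.
\end{proof}

Let $\bG=(z+\bD S)^{-1}$. Let $\omega$ have level $r$ and $S(\omega)\le\kappa$. We replace the
factors $s$ in the definition of $m$ one at a time, and use H\"older's inequality and Lemma
\ref{l:s} with $b=\Re z/(2r)$. This gives
\begin{equation}\label{e:m}
|m-\bG|\prec\frac{\alpha^2}{\Re z},\qquad
|m-\bG|\prec\frac{\alpha^2}{\sqrt{(\Re z+\gamma_p)(\Re z+\gamma_q)}}
\quad\text{for any pair }\{p,q\}\subset\omega .
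\end{equation}

\begin{proof}[Proof of \eqref{e:oneloop}]
Take $z'$ as in \eqref{e:chain}, $\kappa=M^2z'$ and $g=Q_\kappa f_k$. By \eqref{e:factor} and the
second bound in \eqref{e:m}, $\langle g,G_2g\rangle=\langle g,\bG g\rangle+O_\prec(\alpha^2)$. By
Lemma \ref{l:angle}, with $x=|y|^2$,
\begin{align*}
2\langle g,\bG g\rangle&=\beta\int_0^{\kappa-|k|^2/4}
\frac{1+\cos(4\theta_k)(1-16x^2/|k|^4)_+}{z+\bD(|k|^2/4+x)}\dd x\\
&=\frac\beta{\bD}\Big[\log\frac{z+\bD\kappa}{z+\gamma_k/2}
+\cos(4\theta_k)\Psi\Big(\frac{2z}{\gamma_k}\Big)\Big].
\end{align*}
Use this at $(z,k)$, $(z',k)$, $(z',0)$ and $(\mu,0)$, in \eqref{e:incr} and \eqref{e:chain}. The
values at $(z',k)$ and $(z',0)$ differ by a negligible amount, and \eqref{e:oneloop} follows.
\end{proof}

\subsection{Two loops}

\begin{proof}[Proof of \eqref{e:twoloop}]
We work in the fibre $0$. Let $z=\mu e^{-h}$, $\kappa=M^2\mu$ and $Y=\bD\kappa/z$. Put
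\[
g=Q_\kappa f_0,\qquad \phi=\bG g,\qquad v=G_2g,\qquad \tilde v=\tilde G_2g,
\]
where the tilde refers to the model with two clusters. Recall that $\|g\|_-^2\prec\alpha$. By
\eqref{e:factor} and Lemma \ref{l:trunc},
\begin{equation}\label{e:split}
\langle g,G_2g\rangle=\langle g,mg\rangle-\langle\Theta v,\Delta\tilde v\rangle+\negl .
\end{equation}
We evaluate the two terms up to $O_\prec(\alpha^4)$.

\smallskip
\textbf{Step 1: the mode-coupling term.} Let $|q|^2\le\kappa$ and $\gamma=\gamma_q$. We have
$s(t,-q)=s(t,q)$ and $s^2=e^{-2\gamma t}+2e^{-\gamma t}\delta+\delta^2$. Lemma \ref{l:s},
\eqref{e:schur} and \eqref{e:zero} give
\begin{align*}
m(z,\{q,-q\})&=\frac1{z+2\gamma}+2\Big(\hat s(z+\gamma,q)-\frac1{z+2\gamma}\Big)
+\frac{O_\prec(\alpha^4)}{z+\gamma}\\
&=\frac1{z+2\gamma}-\frac{|q|^2\,(\sD(z+\gamma,q)-\bD)}{(z+2\gamma)^2}
+\frac{O_\prec(\alpha^4)}{z+\gamma}.
\end{align*}
Inserting \eqref{e:oneloop} makes an error $O_\prec(\alpha^3)/(z+\gamma)$, whose integral over $q$
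is $O_\prec(\alpha^4)$. Now
$2\langle g,mg\rangle=\frac{2\beta}\pi\int_{|q|^2\le\kappa}\cos^2(2\theta_q)\,m\dd q$. We substitute
$x=\bD|q|^2/z$ and use $\int_0^{2\pi}\cos^2(2\theta)\cos(4\theta)\dd\theta=\pi/2$. This gives
\begin{equation}\label{e:self}
2\langle g,mg\rangle=\frac\beta{\bD}\log(1+Y)-\frac{\beta^2}{\bD^3}I_1(h,Y)+O_\prec(\alpha^4),
\end{equation}
where
\[
I_1(h,Y)=\int_0^Y\frac x{(1+x)^2}
\Big[h-\log\Big(1+\frac{3x}4\Big)+\frac12\Psi\Big(2+\frac4x\Big)\Big]\dd x .
\]

\smallskip
\textbf{Step 2: the solutions at low momenta.} Let $Q=Q_{M\kappa}$. We claim that
\begin{equation}\label{e:low}
\|v_2-\phi\|_++\|Qv_{>2}\|_+\prec\alpha\|g\|_-,\qquad
\|Q(v_3-\bG A_+\phi)\|_+\prec\alpha^2\|g\|_- ,
\end{equation}
and that the same holds with $\tilde v,\tilde A_+$ in place of $v,A_+$.

By \eqref{e:DG}, $W\bG\prec1$. At levels $r=2,3$ of the fibre $0$ the two largest momenta are
comparable. So \eqref{e:m} gives $W|m-\bG|\prec\alpha^2$ on $\{S\le M^2\kappa\}$. With
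\eqref{e:factor}, we get
\begin{equation}\label{e:free}
\|(G_rg')_r-\bG g'\|_+\prec\alpha\|g'\|_-\qquad\text{for }g'=Q_{M^2\kappa}g'\in\cF_r,\ r=2,3 .
\end{equation}
The case $r=2$ and \eqref{e:higher} give the first bound in \eqref{e:low}. For the second, take
$r=3$ and $g'=Q_{M^2\kappa}A_+v_2$. By Lemma \ref{l:edges}(ii),
\[
\|g'\|_-\prec\alpha\|g\|_-,\qquad \|g'-Q_{M^2\kappa}A_+\phi\|_-\prec\alpha^2\|g\|_- .
\]
By \eqref{e:higher}, $Qv_3$ equals $Q(G_3g')_3$ up to a negligible error, so \eqref{e:free} gives
the second bound. Both \eqref{e:higher} and \eqref{e:free} hold with two colours. The same proof
therefore applies to $\tilde v$.

\smallskip
\textbf{Step 3: the vertex term.} By \eqref{e:Delta} we may insert or remove the projection $Q$ on
both sides of $\Delta$ in \eqref{e:split}. The operator $\Delta\tilde P_\kappa$ has norm
$O_\prec(\alpha)$ and changes the level by one. By \eqref{e:low}, the terms in which both levels are
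at least $3$ contribute $O_\prec(\alpha^3\|g\|_-^2)=O_\prec(\alpha^4)$. In the terms that connect
levels $2$ and $3$, we may replace $v$ by $\phi+\bG A_+\phi$ and $\tilde v$ by
$\phi+\bG\tilde A_+\phi$, at the same cost. Up to $O_\prec(\alpha^4)$,
$\langle\Theta v,\Delta\tilde v\rangle$ is therefore
\[
\big\langle\phi,(A_+^*J-\tilde A_+^*)\bG\tilde A_+\phi\big\rangle
-\big\langle\bG A_+\phi,J\tilde A_+\phi-A_+\phi\big\rangle
=\|A_+\phi\|_{\bG}^2-\|\tilde A_+\phi\|_{\bG}^2 .
\]
The terms containing $J$ have cancelled.

A state of level three with two clusters has exactly one pair that can merge. So
$\|\tilde A_+\phi\|^2_{\bG}$ consists of the terms $e=e'$ of $\|A_+\phi\|^2_{\bG}$. The six terms
$e\ne e'$ are equal, and $\mathrm d\omega'=\mathrm dk_1\mathrm dk_2/6$. With $k_3=-k_1-k_2$, the
difference is
\[
4\int\frac{V(k_2,k_3)V(k_1,k_3)\,\phi(\{k_1,-k_1\})\,\phi(\{k_2,-k_2\})}
{z+\frac12\bD\sum_i|k_i|^2}\dd k_1\dd k_2 .
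\]
Rescaling the momenta by $\sqrt{z/\bD}$, we obtain
\begin{equation}\label{e:vertex}
2\langle\Theta v,\Delta\tilde v\rangle=\frac{\beta^2}{\bD^3}I_2(Y)+O_\prec(\alpha^4),
\end{equation}
where, with $\theta_i=\theta_{k_i}$,
\[
I_2(Y)=\frac8{\pi^2}\int_{|k_1|^2,|k_2|^2\le Y}
\frac{|k_1||k_2|\cos(\theta_2+\theta_3)\cos(\theta_1+\theta_3)\cos2\theta_1\cos2\theta_2}
{(1+|k_1|^2)(1+|k_2|^2)(1+\frac12\sum_i|k_i|^2)}\dd k_1\dd k_2 .
\]

\smallskip
\textbf{Step 4: conclusion.} We have $Y=e^hY_0$, with $Y_0=\bD M^2$. By Lemma \ref{l:integrals}, up
to negligible errors,
\[
I_1(h,Y)-I_1(0,Y_0)=\frac{h^2}2+\Big(\frac14-3\log\frac43\Big)h,\qquad
I_2(Y)-I_2(Y_0)=\Big(4-12\log\frac43\Big)h .
\]
The sum is $h^2/2-\fb h$. Now \eqref{e:twoloop} follows from \eqref{e:incr} with $z'=\mu$, together
with \eqref{e:split}, \eqref{e:self} and \eqref{e:vertex}.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

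\subsection{The bulk diffusivity: proof of Theorem \ref{t:D}}
Let $y(\ell)=\sD(e^{-\ell},0)^2$. Squaring \eqref{e:twoloop} and using \eqref{e:DG}, we get
\[
y(\ell+h)-y(\ell)=2\beta h+\frac{2\beta^2\fb h}{y(\ell)}+O_\prec(\ell^{-3/2}),\qquad h\in[0,1].
\]
Since $1/y(\ell)\prec1/\ell$, summation gives $y(\ell)=2\beta\ell+O_\prec(1)$. Hence
$2\beta^2/y(\ell)=\beta/\ell+O_\prec(\ell^{-2})$. So $y(\ell)-2\beta\ell-\beta\fb\log\ell$ varies by
$O_\prec(\ell^{-3/2})$ on $[\ell,\ell+1]$. It therefore has a limit $C'$, and
\begin{equation}\label{e:Dbar}
\bD^2=2\beta\ell+\beta\fb\log\ell+C'+O_\prec(\alpha).
\end{equation}

Now take $\mu=1/t$ and invert \eqref{e:laplace}:
\[
D(t)=\frac1{2\pi i}\int_{\Re\zeta=1}e^\zeta\zeta^{-2}\,\sD(\mu\zeta,0)\dd\zeta .
\]
On this line $|\sD|\le C\ell$, so the part $|\zeta|>M$ is negligible. On the rest,
\eqref{e:oneloop} reads $\sD(\mu\zeta,0)=\bD-(\beta/\bD)\log\zeta+O_\prec(\alpha^2)$. Thus
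\[
D(t)=\bD+\frac{c_*\beta}{\bD}+O_\prec(\alpha^2),\qquad
c_*=-\frac1{2\pi i}\int_{\Re\zeta=1}e^\zeta\zeta^{-2}\log\zeta\dd\zeta .
\]
Squaring and using \eqref{e:Dbar} proves \eqref{e:main}, with $C_\lambda=C'+2c_*\beta$. \qed

\subsection{The superdiffusive scaling: proof of Theorem \ref{t:clt}}
Write $\tau=\tau_\eps$ and take $z=\mu=1/\tau$. By \eqref{e:Dbar}, $\tau\eps^2\bD\to\nu$. Let
$X(t)=H^\eps_N(t)[\varphi]-H^\eps_N(0)[\varphi]$. As in \cite{CMT}, we pass from resolvents to
semigroups and then to finite-dimensional distributions.

\smallskip
\textbf{Step 1: the semigroup.} Define a unitary $\Gamma$ by
$(\Gamma v)(\omega)=\eps^{-n}v(\omega/\eps)$ on $\cF_n$. It is induced by a dilation of the white
noise, and so respects products of random variables. Let $\phi\in\cF_r$, $r\ge1$, have compact
support and norm one, and put $g=\sqrt\mu\,\Gamma\phi$. Then $\|g\|_-\le1$, and $g=Q_\mu g$ for small
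$\eps$. Let $v=G_rg$. By \eqref{e:factor}, the first bound in \eqref{e:m}, and \eqref{e:higher} with
$\kappa=M\mu$,
\[
\|v_r-\bG g\|_+\prec\alpha,\qquad
\sqrt\mu\,\|v_{>r}\|\le\|Q_{M\mu}v_{>r}\|_++M^{-1/2}\|v\|_+\prec\alpha .
\]
Moreover $G_1g=v-G_1A_+^*v_r$, and $\|A_+^*v_r\|_-\prec\alpha$ because
$\|A_+^*Q_\mu\|\prec\alpha$. With Lemma \ref{l:trunc}, we conclude that
$\sqrt\mu\,\|R_1g-\bG g\|\prec\alpha$. Hence
\[
(1-\tau\Gamma^*L\Gamma)^{-1}\to(1+\nu S)^{-1}\quad\text{strongly on }\cF .
\]
By the Trotter--Kato theorem, $\Gamma^*e^{\tau tL}\Gamma\to e^{-\nu tS}$ strongly. The limit is the
Markov semigroup of $(-\Delta)^{1/2}h$.

\smallskip
\textbf{Step 2: finite-dimensional distributions.} Suppose first that the Fourier transforms of the
test functions lie in $C_c^\infty(\R^2\setminus\{0\})$. Then $H^\eps_N(t)[\varphi]$ is a linear
function of $u(\tau t)$, whose kernel tends to $\Gamma(\hat\varphi(-k)/|k|)$ as $N\to\infty$. By the
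Markov property, a joint characteristic function is a matrix element of a product of semigroups and
of multiplications by functions of modulus one. These are contractions, and they converge strongly
in each of the two limits, by Lemma \ref{l:vol} and Step 1. So the finite-dimensional distributions
converge.

For $t\le T$ and every $k$ we have $1-s(\tau t,k)\le C_T\tau\gamma_k$. This follows from Lemma
\ref{l:s} if $|k|^2\le\mu$, and is trivial otherwise. By \eqref{e:var},
$\lim_N\Exp X(t)^2\le C_T\|\varphi\|_{L^2}^2$, uniformly in small $\eps$. The variance of
$H^\eps_N(0)[\psi]$ tends to $\int|\hat\psi|^2|k|^{-2}\dd k$. The same bounds hold for $h$, so the
convergence extends by density to the test functions of the theorem.

\smallskip
\textbf{Step 3: tightness.} We show that the modulus of continuity of $X$ at scale $\delta$ tends to
zero in probability as $N\to\infty$, $\eps\to0$ and $\delta\to0$, in this order. We use the It\^o
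trick on short time intervals and a corrector on long ones. For the exclusion process, tightness on
superdiffusive scales was obtained in \cite{M}, where the limits of the It\^o trick are discussed.

By \eqref{e:sde}, $X$ is the sum of a Brownian motion of variance $O(\tau\eps^2t)$ and of
$\int_0^{\tau t}F^N(u(t'))\dd t'$. As $N\to\infty$, $F^N$ tends to $F_1+F_2$, which are given in the
fibre $k$ by
\[
F_1=-\tfrac12|k|\,\hat\varphi(-k/\eps)\,1_k,\qquad F_2=\hat\varphi(-k/\eps)\,f_k .
\]
The It\^o trick (\cite{GJ} and \cite[Lemma 4.1]{CES}, with Gaussian hypercontractivity) states that
for $F$ in the first two chaoses and $p\ge2$,
\[
\Big\|\sup_{t'\le t}\Big|\int_0^{t'}F(u(t''))\dd t''\Big|\Big\|_{L^p}\le C_p\sqrt t\,\|F\|_{1/S},
\]
where the norm is that of the discrete model. Here
\[
\limsup_N\|F^N\|^2_{1/S}\le C\int|\hat\varphi(k/\eps)|^2\big(1+\log^+\tfrac1{|k|}\big)\dd k
\le C\eps^2\ell .
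\]
Hence $\limsup_N\Exp\sup_{t\le\ell^{-3/4}}X(t)^8\le C/\ell$. By stationarity and a union bound, the
largest oscillation of $X$ between consecutive points of the grid $\ell^{-3/4}\Z\cap[0,T+1]$ tends to
zero in probability. It remains to control $X$ on the grid.

Let $\chi=R_2(\mu)F_2$. By Lemmas \ref{l:trunc} and \ref{l:incr},
$\|\chi\|^2\prec\eps^2\tau\alpha\prec1/\ell$. By the definition of $\sD$,
\[
\Upsilon:=\tau(F_1+F_2+L\chi)=\chi+\tau\,\sD(\mu,k)F_1 .
\]
We bound $\sD$ by \eqref{e:zero} for $|k|^2\le M\mu$, and by $C\ell$ otherwise. Since $\hat\varphi$
decays rapidly, this gives $\|\Upsilon\|\le C$. As $\cC$ is a core, the proof of Lemma \ref{l:vol}
provides real polynomials $\chi^N\to\chi$ with $L^N\chi^N\to L\chi$. Put
$\Upsilon^N=\tau(F^N+L^N\chi^N)$. Then
\[
\mathcal M(t)=X(t)+\chi^N(u(\tau t))-\chi^N(u(0))-\int_0^t\Upsilon^N(u(\tau t'))\dd t'
\]
is a martingale with stationary increments.

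For large $N$, the maximum of $|\chi^N(u(\tau t))|^2$ over the grid has expectation
$O_\prec(\ell^{-1/4})$. The time integral is tight, since its derivative is bounded in $L^2$.
Finally, for $a>0$, Doob's inequality gives
\[
a\,\mathbf P\Big(\sup_{t\le\delta}|\mathcal M(t)|>3a\Big)\le\Exp(|\mathcal M(\delta)|-2a)_+
\le\Exp(|X(\delta)|-a)_++\frac{\delta^2\|\Upsilon^N\|^2}a+2\|\chi^N\| .
\]
By Step 2, $X(\delta)$ is bounded in $L^2$ and tends in law to a centred Gaussian variable of
variance $O(\delta)$. After $N\to\infty$ and $\eps\to0$, the right-hand side is thus $o(\delta)$. A
union bound over $O(1/\delta)$ intervals controls the modulus of continuity of $\mathcal M$, and
hence that of $X$. \qed

\subsection{The height at large times: proof of Theorem \ref{t:var}}
Take $\mu=1/t$. We first show that, for every $k\ne0$,
\begin{equation}\label{e:decay}
|s(t,k)|\le\frac{C\ell^3}{t|k|^2}.
\end{equation}
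We use a polynomial weight in the level, as in \cite{LY}. Let $\Re z=\mu$ and $v=R_2(z)f_k$.
Conjugate $L_2$ by $\min(\cN+\ell,n_0)$. By Lemma \ref{l:A} with $w(x)=x/(\mu+x)$, this changes it
by an operator whose norm from $\|\cdot\|_{\mu+S}$ to $\|\cdot\|_{1/(\mu+S)}$ is at most
\[
C\sup_n\frac{(\ell+n^{3/2})^{1/2}}{n+\ell}\le\frac12 .
\]
Using \eqref{e:bare} and letting $n_0\to\infty$, we get $\|\cN v\|^2_{S}\le C\ell^3$. In the fibre
$k$ we have $|k|^2\le2\cN S$. Hence $|k|^2|\partial_z\sD|\le2|k|^2\|v\|^2\le C\ell^3$, and
$|\partial_z\hat s|\le C\ell^3|\hat s|^2$ by \eqref{e:schur}.

Next, $\frac{\mathrm d}{\mathrm dt'}\|e^{t'L}1_k\|^2\le-|k|^2s(t',k)^2$, so that
$\int_0^\infty s(t',k)^2\dd t'\le|k|^{-2}$. By Plancherel's identity, the integral of
$|\partial_z\hat s|$ over the line $\Re z=\mu$ is at most $C\ell^3/|k|^2$. Laplace inversion gives
\eqref{e:decay}.

In \eqref{e:var}, we use \eqref{e:decay} for $|k|^2>M\mu$, and Lemma \ref{l:s} with $b=\mu$
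otherwise. The variance is then
\[
2\int|\hat\varphi(k)|^2\,\frac{1-e^{-\bD t|k|^2/2}}{|k|^2}\dd k+O_\prec(\alpha^2)
=2\pi|\hat\varphi(0)|^2\log(\bD t)+c_\varphi+o(1).
\]
Since $\hat\varphi(0)=\frac1{2\pi}\int\varphi$ and $\bD^2/\log t\to2\beta$, the theorem follows. \qed

\appendix
\section{Some explicit integrals}

\begin{lemma}\label{l:angle}
The average of $\cos^2(\theta_{p/2+y}+\theta_{p/2-y})$ over the circle $|y|=\rho$ is
\[
\tfrac12+\tfrac12\cos(4\theta_p)\big(1-16\rho^4/|p|^4\big)_+ ,
\]
where the second term is zero if $p=0$.
\end{lemma}

\begin{proof}
View the momenta as complex numbers, and put $w=y^2$ and $c=p^2/4$. Then
$e^{2i(\theta_{p/2+y}+\theta_{p/2-y})}=(c-w)/(\bar c-\bar w)$. Expand the denominator in a geometric
series. The average over the argument of $w$ is $0$ if $|w|>|c|$, and
$(c/\bar c)(1-|w|^2/|c|^2)$ if $|w|<|c|$. Take real parts.
\end{proof}

\begin{lemma}\label{l:integrals}
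There are constants $c_1,c_2$ such that, as $Y\to\infty$ and uniformly in $h\in[0,1]$,
\begin{align*}
I_1(h,Y)&=h(\log Y-1)-\tfrac12(\log Y)^2+\big(\tfrac54-3\log\tfrac43\big)\log Y+c_1+O(Y^{-1/2}),\\
I_2(Y)&=\big(4-12\log\tfrac43\big)\log Y+c_2+O(Y^{-1/2}).
\end{align*}
\end{lemma}

\begin{proof}
We have $\int_0^Yx(1+x)^{-2}\dd x=\log Y-1+O(1/Y)$, which gives the term in $h$. For large $x$, the
rest of the integrand of $I_1$ is
\[
\frac1x\Big(-\log x+\log\frac43+\frac12\Psi(2)\Big)+O(x^{-3/2}).
\]
Moreover $\Psi(2)=\int_0^1(3-x-\frac8{3+x})\dd x=\frac52-8\log\frac43$. This proves the first
formula.

For $I_2$, let $r_i=|k_i|$. On the region $\max(r_1,r_2)\ge1$, drop the three $1$'s in the
denominator. For $r_1\ge r_2$ this changes the integrand by at most
$Cr_1^{-3}r_2^{-1}(1+r_2^2)^{-1}$. The integral thus changes by a constant plus $O(Y^{-1/2})$.

The new integrand is homogeneous. Put $\vartheta=\theta_1-\theta_2$, $r_1/r_2=e^u$, $c=\cosh u$ and
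$s=\sinh u$. Then $\frac12\sum_i|k_i|^2=r_1r_2(2c+\cos\vartheta)$. The average of the product of the
four cosines over simultaneous rotations of $k_1,k_2$ is
\[
\tfrac18\big(\cos\vartheta+\cos3\vartheta+\cos(2\theta_3-\theta_1-\theta_2)\big),
\qquad\text{and}\qquad
\cos(2\theta_3-\theta_1-\theta_2)=\frac{1+c\cos\vartheta}{c+\cos\vartheta}.
\]
The variable $\log\max(r_1,r_2)$ ranges over $[0,\frac12\log Y]$. So the coefficient of $\log Y$ is
$4\int_0^\infty\Phi(u)\dd u$, where
\[
\Phi(u)=\frac1{2\pi}\int_0^{2\pi}
\Big(\cos\vartheta+\cos3\vartheta+\frac{1+c\cos\vartheta}{c+\cos\vartheta}\Big)
\frac{\mathrm d\vartheta}{2c+\cos\vartheta}.
\]
For $a>1$, the average of $\cos(n\vartheta)/(a+\cos\vartheta)$ is
$(\sqrt{a^2-1}-a)^n/\sqrt{a^2-1}$. Also
\[
\frac{1+cx}{(c+x)(2c+x)}=\frac{1-c^2}{c\,(c+x)}+\frac{2c^2-1}{c\,(2c+x)} .
\]
With $\varrho=\sqrt{4c^2-1}=\sqrt{4s^2+3}$, we find for $u>0$
\[
\Phi(u)=16c^2-\frac{32c^3-6c+1/c}\varrho-\frac sc .
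\]
This is the derivative of
\[
8u+8sc-4s\varrho-7\operatorname{arsinh}\frac{2s}{\sqrt3}-\operatorname{artanh}\frac s\varrho-\log c ,
\]
which vanishes at $u=0$ and tends to $1-3\log\frac43$ as $u\to\infty$. This proves the second
formula.
\end{proof}

\end{document}
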